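# Explicit Gabidulin codes are efficiently list decodable up to capacity

Claude

*Autonomous unpublished manuscript*

**Abstract.** It has been open whether any family of Gabidulin codes can be list decoded in polynomial time from a larger fraction of errors than unique decoding allows. We construct such families over every finite field, and they reach list-decoding capacity. For fixed $q$, rate $R$ and $\varepsilon>0$, we give explicit Gabidulin codes of length $n$ over $\mathbb F_{q^m}$, with $m=O_{q,R}(n/\varepsilon^2)$, and a deterministic polynomial-time algorithm that finds all codewords within rank distance $(1-R-\varepsilon)n$ of any word. The list has size $O(1/\varepsilon)$, which is optimal. There is no folding and no passage to a subcode, so the codes are $\mathbb F_{q^m}$-linear and have maximum rank distance. The key is to evaluate on a subspace where a second generator of the Galois group agrees with a low-degree polynomial in the Frobenius map.

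## 1. Introduction

The rank $\operatorname{rk}(y)$ of $y\in\mathbb F_{q^m}^n$ is the dimension of the $\mathbb F_q$-span of its entries. Given $\mathbb F_q$-independent points $\alpha_0,\dots,\alpha_{n-1}\in\mathbb F_{q^m}$, the *Gabidulin code* of dimension $k$ [6, 8] consists of the vectors

$$\Big(\sum_{j<k} f_j\,\alpha_i^{q^j}\Big)_{0\le i<n},\qquad f_j\in\mathbb F_{q^m}.$$

It has rate $R=k/n$ and the largest possible minimum rank distance, $n-k+1$. Classical algorithms correct errors of rank up to $(n-k)/2$.

Couvreur and Pratihar [5] stress how few rank-metric codes have efficient decoders. They use several Galois automorphisms to decode rank Reed–Muller codes up to half the minimum distance. Going beyond half the distance is a long-standing problem even for Gabidulin codes. Guo, Xing, Yuan and Zhang state it as follows [9, Open Problem 1.1]:

> Are Gabidulin codes algorithmically or combinatorially list decodable beyond the unique decoding radius in the rank metric?

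They settled the combinatorial part using random evaluation points. We settle the algorithmic part using explicit ones.

### Previous results

**Limits.** A linear code with list size $\ell$ has decoding radius at most $\frac{\ell}{\ell+1}(n-k)$. This is the generalized Singleton bound ([20], [9, Lemma 1.2]). Thus capacity is $1-R$, and radius $(1-R-\varepsilon)n$ requires $\ell\ge(1-R-\varepsilon)/\varepsilon$.

Reed–Solomon codes were recently shown to be efficiently list decodable up to capacity [3]. No such theorem can hold for all Gabidulin codes. Wachter-Zeh [22] proved exponential lower bounds on their list sizes, and Raviv and Wachter-Zeh [19] found Gabidulin codes with exponential lists immediately beyond half the distance.

**Algorithms for other codes.** Guruswami and Xing [14] list decoded randomly chosen *subcodes* of Gabidulin codes up to capacity. Guruswami, Wang and Xing [13] made the subcodes explicit, with much larger lists. Other modified codes allow smaller $m/n$ at smaller radii [17, 23].

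**Existence without algorithms.** Random Gabidulin codes have optimal list sizes when $q\ge n-k-1$ [9, 10]. Yuan and Zhu [24] proved that they achieve capacity for every $q$, with $m=O(n/\varepsilon^2)$.

At radius $(1-R-\varepsilon)n$ the results compare as follows.

| | Code | Explicit | Efficient decoder | List size | $m/n$ |
|---|---|---|---|---|---|
| [14] | subcode | no | yes | $O(1/\varepsilon)$ | $O(1/\varepsilon^2)$ |
| [13] | subcode | yes | yes | $q^{O(1/\varepsilon^4)}$ | $O(1/\varepsilon^2)$ |
| [24] | Gabidulin | no | no | $O(1/\varepsilon)$ | $O(1/\varepsilon^2)$ |
| This paper | Gabidulin | yes | yes | $O(1/\varepsilon)$ | $O_{q,R}(1/\varepsilon^2)$ |

### New results

"Explicit" means computable in deterministic polynomial time. A code is *efficiently $(t,\ell)$-list decodable* if every word has at most $\ell$ codewords within rank distance $t$, and a deterministic polynomial-time algorithm finds them.

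**Theorem 1.** *Fix a power $q$ of a prime $p$.*

1. *Fix $0<R<1$ and $0<\varepsilon<1-R$. For infinitely many $n$ there is an explicit Gabidulin code of length $n$ and dimension $\lceil Rn\rceil$, with $m=O\big(pn/(R^4\varepsilon^2)\big)$, that is efficiently*
$$\big((1-R-\varepsilon)n,\ \lceil 2(1-R)/\varepsilon\rceil\big)\text{-list decodable.}$$

2. *Fix $\ell$. For all $k\le n$ there is an explicit $[n,k]$ Gabidulin code with $m=n^{1+o(1)}$ that is efficiently $\big(\frac{\ell}{\ell+1}(n-k)-o(n),\ \ell\big)$-list decodable.*

3. *Fix $\ell$. For all $k\le n$ there is an explicit $[n,k]$ Gabidulin code with $m=O(p^2\ell^4n^2)$ that is efficiently*
$$\Big(\frac{\ell}{\ell+1}(n-k)-\frac{(\ell-1)(\ell-2)}{2(\ell+1)},\ \ell\Big)\text{-list decodable.}$$

Part 3 is within $\ell/2$ errors of the generalized Singleton bound, and meets it exactly for $\ell=2$. All the list bounds hold in the stronger average-radius sense. In that sense, meeting the bound exactly at constant rate requires $m=\Omega(n^2)$ [9], so for $\ell=2$ our extension degree has optimal order.

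To our knowledge, these are also the first explicit rank-metric codes of any kind that reach capacity with list size $O(1/\varepsilon)$. The decoder extends to Kötter–Kschischang subspace codes (Corollary 10).

Our evaluation points are special. By [19] some restriction on them is unavoidable. We do not give a decoder for random evaluation points, and we prove nothing about the square case $m=n$.

### The idea

Let $\sigma(x)=x^q$. Guruswami and Xing [14] choose evaluation points in a subfield and apply an automorphism $\tau$ that fixes it. Each $\tau^i(y)$ is then another noisy codeword, and it agrees with its codeword on the same subspace as $y$ does. This gives an equation for the message. However, $\tau$ has a large fixed field, so the equation has exponentially many solutions.

We ask only that $\tau$ agree with a *low-degree polynomial* $g(\sigma)$ on the evaluation points. This is compatible with $\tau$ generating the whole Galois group. The solutions then form a coset of a module of bounded rank over the commutative ring $\mathbb F_q[\sigma]$. A second property of the points turns the remaining problem into one about scalar multiplication, which a second interpolation solves.

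Several ingredients have precedents.

- Matching a high Frobenius power with a low-degree map is the principle behind folded Reed–Solomon codes [12].
- Split polynomials with a large gap below the leading term were used for list-size lower bounds in [2].
- The case $k=1$, $s=2$ of Lemma 5 is the gap argument for cyclic subspace codes in [1].
- The second interpolation is in the spirit of [11, 18].
- The partition argument in Section 5 adapts one of Chen and Zhang [4].

## 2. The construction

Write $K=\mathbb F_q$. Choose a power $Q>1$ of $p$ and an integer $e\ge2$, and put

$$m=Q^e-1,\qquad h=Q^{e-1},\qquad \gamma=Q^{e-2},\qquad L=\mathbb F_{q^m},\qquad \tau=\sigma^h.$$

Let $\mathcal P=L[X;\sigma]$ be the ring of polynomials $\sum f_iX^i$ with multiplication rule $X\lambda=\lambda^qX$. It contains the commutative ring $K[X]$. It acts on $L$ by

$$f\cdot x=\sum_i f_i\,x^{q^i}.$$

We always write this action with a dot. An expression such as $u(X^j)$ or $u(\xi)$, for $u\in K[X]$, means ordinary substitution. We write $\mathcal P_k$ and $K[X]_k$ for the elements of degree less than $k$. Dimensions are over $K$ unless stated otherwise.

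We use two standard facts.

**(F1)** A nonzero $f\in\mathcal P$ has a kernel of dimension at most $\deg f$ on $L$. Hence, by counting dimensions, every $K$-linear map $L\to L$ is given by an element of $\mathcal P_m$.

**(F2)** If $\lambda_1,\dots,\lambda_s\in L$ are $K$-independent, the matrix $(\tau^i(\lambda_c))_{0\le i<s,\,1\le c\le s}$ is invertible.

For (F2), note that $\gcd(h,m)=1$, so the $\lambda_c$ remain independent over $\mathbb F_{q^h}$. The matrix is their Moore matrix over that field.

### A subspace on which $\tau$ has low degree

Let

$$g=1-\sum_{i=0}^{e-2}X^{Q^i},\qquad P=X^h-g=\sum_{i=0}^{e-1}X^{Q^i}-1 .$$

The polynomial $g$ has degree $\gamma$ and constant term $1$. Since $P^Q-P=X^{Q^e}-X$ and $P(0)\ne0$, the polynomial $P$ divides $X^m-1$.

Let $\nu$ generate a normal basis of $L/K$, and set

$$\beta=\frac{X^m-1}{P}\cdot\nu,\qquad V=K[X]\cdot\beta .$$

The annihilator of $\beta$ in $K[X]$ is generated by $P$. So $z\mapsto z\cdot\beta$ is a bijection $K[X]_h\to V$, and

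$$\tau(v)=g\cdot v\qquad\text{for all }v\in V. \tag{1}$$

### The evaluation points

Choose positive integers $n,J$ with

$$\tfrac12J(J+3)\,n\le h. \tag{2}$$

Put $o_j=\frac12(j-1)(j+2)n$. Then $o_1=0$, $o_{j+1}-o_j=(j+1)n$ and $o_{J+1}\le h$. The evaluation points are

$$\boxed{\ \alpha_i=\sum_{j=1}^{J}\beta^{\,q^{\,o_j+ij}}\qquad(0\le i<n).\ } \tag{3}$$

To work with their span, let $U=K[X]_n$. For $u\in U$ define

$$\tilde u=\sum_{j=1}^JX^{o_j}u(X^j),\qquad \alpha(u)=\tilde u\cdot\beta\in V,$$

so that $\alpha_i=\alpha(X^i)$.

For $z=\sum z_iX^i\in K[X]_h$, define its $j$th *block* as $[z]_j=\sum_{0\le i<(j+1)n}z_{o_j+i}X^i$. If $\varphi,u\in K[X]_n$, then $\varphi(X)u(X^j)$ has degree less than $(j+1)n$. Therefore

$$\varphi\tilde u\in K[X]_h\qquad\text{and}\qquad[\varphi\tilde u]_j=\varphi(X)\,u(X^j)\quad(1\le j\le J). \tag{4}$$

Taking $\varphi=1$ and $j=1$ shows that $\alpha$ is injective. So the points (3) are independent.

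Extension fields of $K$ can be built deterministically in time polynomial in their degree, $p$ and $\log q$ [21]. Normal bases can be found in deterministic polynomial time [16]. Since $p\le m$, the points are explicit.

We can now state the precise result.

**Theorem 2.** *Assume (2). Let $1\le k\le n$ and $\ell\ge1$ satisfy $J\ge\min(\ell,n/k)$. Let $\mathcal C$ be the Gabidulin code of dimension $k$ on the points (3), and put*

$$D=\ell(n-k+1)-\gamma\binom{\ell}{2}.$$

*(a) For every $y\in L^n$ and all distinct $c_0,\dots,c_\ell\in\mathcal C$, we have $\sum_{i=0}^\ell\operatorname{rk}(y-c_i)\ge D$.*

*(b) Given $y$ and an integer $t\ge0$ with $(\ell+1)t<D$, the at most $\ell$ codewords within distance $t$ of $y$ can be found deterministically in time $q^{\ell-1}\operatorname{poly}(m,\ell,2^J,\log q)$.*

Throughout the proof we write

$$\kappa(s)=s(k-1)+\gamma\binom s2,\qquad \bar\kappa=\kappa(\ell)/\ell .$$

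Thus $D=\ell n-\kappa(\ell)$ and $\bar\kappa\ge k-1$. Also $\kappa(s)\le s\bar\kappa$ for $s\le\ell$.

## 3. Frames and a kernel bound

For $f\in\mathcal P$, let $f^\tau$ be obtained by applying $\tau$ to its coefficients, and define

$$\Delta f=f^\tau g .$$

The map $\Delta$ is right $K[X]$-linear, because $\tau$ fixes $K[X]$ and $g$ commutes with $K[X]$. Moreover $\Delta^if=f^{\tau^i}g^i$. This has degree at most $\deg f+i\gamma$, and its constant term is $\tau^i$ of the constant term of $f$.

By (1), $\tau(f\cdot v)=f^\tau\cdot\tau(v)=(\Delta f)\cdot v$ for $v\in V$. Iterating gives

$$\tau^i(f\cdot v)=(\Delta^if)\cdot v\qquad(v\in V). \tag{5}$$

**Definition.** A *frame* of a $K$-subspace $\mathcal F\subseteq\mathcal P_k$ is a tuple $G_1,\dots,G_s\in\mathcal P_k$ with three properties.

1. The constant terms of the $G_c$ are $K$-independent.
2. Every $f\in\mathcal F$ can be written as $f=\sum_cG_c\varphi_c$ with $\varphi_c\in K[X]_k$.
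3. For some $b\ge0$, each $G_cX^b$ lies in the right $K[X]$-module generated by $\mathcal F$.

Property 1 makes the $G_c$ right independent over $K[X]$. Indeed, given a nontrivial relation, cancel the largest common power of $X$ and take constant terms. So the *coordinate vector* $\varphi^f=(\varphi^f_1,\dots,\varphi^f_s)$ in property 2 is unique and depends $K$-linearly on $f$. By property 3, the vectors $\varphi^f$ for $f\in\mathcal F$ span $K(X)^s$ over $K(X)$.

The next lemma is the usual reduction to a minimal polynomial basis [7].

**Lemma 3.** *Every subspace $\mathcal F\subseteq\mathcal P_k$ has a frame of size $s\le\dim\mathcal F$, computable in polynomial time.*

*Proof.* Start with a basis of $\mathcal F$ as the list $(G_c)$. Suppose there is a nontrivial $K$-linear relation, with coefficients $\lambda_c$, among the leading coefficients or among the constant terms. Among the indices with $\lambda_c\ne0$, choose $c_0$ with $\deg G_{c_0}$ largest.

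- For a relation among leading coefficients, replace $G_{c_0}$ by $\sum_{c:\lambda_c\neq0}\lambda_cG_cX^{\deg G_{c_0}-\deg G_c}$.
- For a relation among constant terms, write $\sum_c\lambda_cG_c=G'X$ and replace $G_{c_0}$ by $G'$.

Discard the new element if it is zero. Each move preserves property 3 and the inclusion $\mathcal F\subseteq\sum_cG_cK[X]$. Each move lowers the degree of one element or removes it, so there are at most $k\dim\mathcal F$ moves.

At the end, property 1 holds and the leading coefficients are independent. The latter gives $\deg\sum_cG_c\varphi_c=\max_c(\deg G_c+\deg\varphi_c)$, and property 2 follows. ∎

**Lemma 4.** *Let $G_1,\dots,G_s\in\mathcal P$ have $K$-independent constant terms. If $B_0,\dots,B_{s-1}\in\mathcal P$ satisfy $\sum_iB_i\,\Delta^iG_c=0$ for every $c$, then all $B_i$ are zero.*

*Proof.* Suppose not. Let $X^o$ be the lowest power occurring in any $B_i$, and let $b_i$ be its coefficient in $B_i$. Let $\lambda_c$ be the constant term of $G_c$. The coefficient of $X^o$ in the $c$th equation gives

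$$\sum_ib_i\,\sigma^o\big(\tau^i(\lambda_c)\big)=0 .$$

Applying $\sigma^{-o}$ and (F2) shows that all $b_i$ vanish, a contradiction. ∎

A single equation over $L$ in $s$ unknowns has at least $(s-1)m$ dimensions of solutions in $L^s$. The next lemma shows that very few of them lie in $V^s$.

**Lemma 5 (kernel bound).** *If $G_1,\dots,G_s\in\mathcal P_k$ have $K$-independent constant terms, then*

$$N=\Big\{(v_1,\dots,v_s)\in V^s:\ \sum_cG_c\cdot v_c=0\Big\}$$

*has dimension at most $\kappa(s)$.*

*Proof.* Take an integer $T\ge m+k+s\gamma$ and consider the left $L$-linear map

$$(\mathcal P_T)^s\to\operatorname{Hom}_K(N,L),\qquad (H_c)_c\mapsto\Big(v\mapsto\sum_cH_c\cdot v_c\Big).$$

It is surjective by (F1). Its source has $L$-dimension $sT$, and its target has $L$-dimension $\dim_KN$.

For $0\le i<s$, let $B_i$ have degree less than $T-(k-1)-i\gamma$. Put $H_c=\sum_iB_i\,\Delta^iG_c\in\mathcal P_T$. For $v\in N$, equation (5) gives

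$$\sum_cH_c\cdot v_c=\sum_iB_i\cdot\tau^i\Big(\sum_cG_c\cdot v_c\Big)=0 .$$

So $(H_c)_c$ lies in the kernel. By Lemma 4, these tuples form an $L$-space of dimension

$$\sum_{i<s}\big(T-(k-1)-i\gamma\big)=sT-\kappa(s).$$

Hence $\dim_KN\le\kappa(s)$. ∎

## 4. Reduction to scalar multiplication

Let $M=\operatorname{lcm}(1,\dots,J)$, so $M=2^{O(J)}$. Let $\mathcal F\subseteq\mathcal P_k$ have dimension $d\ge1$ and a frame of size $s$. Define the $K$-linear map

$$\Phi:\mathcal F\to K[X]^{sJ},\qquad \Phi(f)=\big(\varphi^f_c(X^{M/j})\big)_{1\le c\le s,\ 1\le j\le J}.$$

**Lemma 6.** *The $K(X)$-span of $\Phi(\mathcal F)$ has dimension at least $\min(d,\,s+J-1)$ over $K(X)$.*

*Proof.* First let $y_1,\dots,y_b\in K(X)$, with $b\le J$, have orders $\omega_1<\dots<\omega_b$ at $X=0$. In the expansion of $\det\big(y_i(X^{M/j})\big)_{i,j\le b}$, the term of a permutation $\pi$ has order $\sum_i\omega_iM/\pi(i)$. By the strict rearrangement inequality, the identity is the only permutation that minimizes this sum. So the determinant is nonzero.

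Now let $Z=\{\varphi^f:f\in\mathcal F\}$. This is a $d$-dimensional $K$-space that spans $K(X)^s$. Multiplying $Z$ by a matrix $A\in\mathrm{GL}_s(K(X))$ multiplies the vectors $\Phi(f)$ by an invertible block diagonal matrix, with blocks $A(X^{M/j})$. So we may assume that $Z\subseteq K(X)^s$ contains the $s$ unit vectors.

Let $Z_c=\{z\in Z:z_{c+1}=\dots=z_s=0\}$, and let $Y_c\subseteq K(X)$ be the projection of $Z_c$ to coordinate $c$. The numbers $d_c=\dim Y_c$ satisfy $d_c\ge1$ and $\sum_c d_c=d$.

Put $b_c=\min(d_c,J)$. By Gaussian elimination on Laurent expansions, $Y_c$ contains $b_c$ nonzero elements with distinct orders at $0$. Lift them to $Z_c$. Form the matrix whose rows are the substituted versions of all these lifts and whose columns are the pairs $(c,j)$ with $j\le b_c$. It is block triangular, and its diagonal blocks are invertible by the first paragraph.

The dimension is therefore at least $\sum_c\min(d_c,J)$. This sum equals $d$ if every $d_c\le J$, and is at least $J+s-1$ otherwise. ∎

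We represent received data by a $K$-subspace $\mathcal Y\subseteq U\times L$. The *agreement space* of $f\in\mathcal P_k$ is

$$A_f=\{u\in U:\ (u,\ f\cdot\alpha(u))\in\mathcal Y\}.$$

A received word $y\in L^n$ defines a $K$-linear map $U\to L$ by $X^i\mapsto y_i$. If $\mathcal Y$ is the graph of this map, then

$$\dim\mathcal Y=n,\qquad \dim A_f=n-\operatorname{rk}\big(y-(f\cdot\alpha_i)_i\big). \tag{6}$$

**Proposition 7.** *Given $\mathcal Y$, an element $f_0\in\mathcal P_k$, and $\mathcal F$ with its frame, one can compute by linear algebra a $K$-subspace $W\subseteq K[X]^{1+sJ}$ such that*

$$\dim W\le\dim\mathcal Y+\kappa(s)$$

*and*

$$u(X^M)\,\big(1,\Phi(f)\big)\in W\qquad\text{for all }f\in\mathcal F\text{ and }u\in A_{f_0+f}.$$

*Proof.* Let $W_0$ be the preimage of $\mathcal Y$ under the $K$-linear map

$$U\times(K[X]_h)^s\to U\times L,\qquad (u,z)\mapsto\Big(u,\ f_0\cdot\alpha(u)+\sum_cG_c\cdot(z_c\cdot\beta)\Big).$$

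The kernel of this map is isomorphic to the space $N$ of Lemma 5. So $\dim W_0\le\dim\mathcal Y+\kappa(s)$.

Let $W$ be the image of $W_0$ under the $K$-linear map

$$(u,z)\mapsto\Big(u(X^M),\ \big([z_c]_j(X^{M/j})\big)_{c,j}\Big).$$

Suppose $f\in\mathcal F$ and $u\in A_{f_0+f}$. Put $z_c=\varphi_c^f\tilde u$, which lies in $K[X]_h$ by (4). Then $\sum_cG_c\cdot(z_c\cdot\beta)=f\cdot\alpha(u)$, so $(u,z)\in W_0$. By (4) again,

$$[z_c]_j(X^{M/j})=\varphi_c^f(X^{M/j})\,u(X^M).$$

So the image of $(u,z)$ is $u(X^M)(1,\Phi(f))$. ∎

## 5. The list size

Theorem 2(a) follows from the next proposition with $b=\ell$, using (6) and $\dim\sum_iA_i\le n$.

**Proposition 8.** *Assume $J\ge\min(\ell,n/k)$. Let $f_0,\dots,f_b\in\mathcal P_k$ be distinct, where $b\le\ell$, and let $A_i$ be the agreement space of $f_i$ with a word $y$. Then*

$$\sum_{i=0}^b\dim A_i\le\dim\Big(\sum_{i=0}^bA_i\Big)+b\,\bar\kappa .$$

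*Proof.* We use induction on $b$. The case $b=0$ is trivial. If some $\dim A_i\le\bar\kappa$, remove $f_i$ and apply the induction hypothesis. So assume that $a=\min_i\dim A_i$ exceeds $\bar\kappa$. In particular $a\ge k$.

Let $A=\sum_iA_i$. Let $\mathcal F$ be the $K$-span of the $f_i-f_0$, with dimension $d$ and a frame of size $s$. Then $1\le s\le d\le b\le\ell$. Put

$$x_i=\big(1,\Phi(f_i-f_0)\big),\qquad \hat A_i=\{u(X^M):u\in A_i\},\qquad S=\sum_i\hat A_i\,x_i .$$

Apply Proposition 7 with $\mathcal Y$ the graph of $y$ restricted to $A$. This restriction does not change the $A_i$. We get $S\subseteq W$, so

$$\dim S\le\dim A+s\bar\kappa . \tag{7}$$

Let $r$ be the dimension of the $K(X)$-span of $\Phi(\mathcal F)$. The $x_i$ span a $K(X)$-space of dimension $r+1$. Choose a basis of it from among the $x_i$, with coordinate functionals $\lambda_0,\dots,\lambda_r$. Let $I_j$ be the set of indices $i$ for which $\lambda_j(x_i)$ is the last nonzero coordinate of $x_i$. The sets $I_0,\dots,I_r$ are nonempty and partition $\{0,\dots,b\}$.

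Filter $S$ by the subspaces $S_j$ on which $\lambda_{j+1},\dots,\lambda_r$ vanish, with $S_{-1}=0$. Then $S_j/S_{j-1}\cong\lambda_j(S_j)$, and $\lambda_j(S_j)$ contains $\lambda_j(x_i)\hat A_i$ for each $i\in I_j$. Hence

$$\dim S\ \ge\ \sum_{j=0}^r\dim\Big(\sum_{i\in I_j}\lambda_j(x_i)\hat A_i\Big)\ \ge\ (r+1)a. \tag{8}$$

We claim that $r=d$. Clearly $r\le d$. If $r<d$, Lemma 6 gives $s+J-1\le r<\ell$. So $J<\ell$, and therefore $Ja\ge Jk\ge n$. Then

$$(r+1)a\ge sa+Ja>s\bar\kappa+n,$$

which contradicts (7) and (8).

The $K$-span of the $x_i$ has dimension at most $d+1=r+1$. So the chosen basis is also a $K$-basis of that span, and every $\lambda_j(x_i)$ lies in $K$. The first inequality in (8) now reads

$$\dim S\ge\sum_{j=0}^d\dim\Big(\sum_{i\in I_j}A_i\Big).$$

Since $d\ge1$, each $I_j$ is a proper subset of $\{0,\dots,b\}$. The induction hypothesis gives

$$\dim S\ \ge\ \sum_{j=0}^d\Big(\sum_{i\in I_j}\dim A_i-(|I_j|-1)\bar\kappa\Big)=\sum_i\dim A_i-(b-d)\bar\kappa .$$

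Combine this with (7) and $s\le d$. ∎

## 6. The decoder

We prove a statement for arbitrary received subspaces.

**Theorem 9.** *Assume (2) and $1\le k\le n$. Let $\mathcal Y\subseteq U\times L$ have dimension $w$, and let $a$ be an integer with*

$$(\ell+1)a>w+\kappa(\ell). \tag{9}$$

*Assume that $J\ge\ell$ or $Ja\ge w$. In deterministic time $\operatorname{poly}(m,\ell,2^J,\log q)$ one can compute a possibly empty affine $K$-subspace of $\mathcal P_k$, of dimension at most $\ell-1$, that contains*

$$\mathcal L=\{f\in\mathcal P_k:\dim A_f\ge a\}.$$

*Proof.* If $a>\min(n,w)$, then $\mathcal L$ is empty and we stop. Otherwise (9) gives $\ell a>\kappa(\ell)$, that is, $a>\bar\kappa$.

**Step 1: an affine space whose frames are small.** Find $B,B_0,\dots,B_{\ell-1}\in\mathcal P$, not all zero, with

$$\deg B<a,\qquad \deg B_i<a-(k-1)-i\gamma,$$

such that

$$B\cdot\alpha(u)+\sum_{i<\ell}B_i\cdot\tau^i(z)=0\qquad\text{for all }(u,z)\in\mathcal Y .$$

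A nonpositive degree bound means that $B_i=0$. It suffices to impose the condition on a $K$-basis of $\mathcal Y$. This gives $w$ homogeneous $L$-linear equations in at least $(\ell+1)a-\kappa(\ell)>w$ unknowns, so a solution exists.

Let $f\in\mathcal L$. By (5), the polynomial $B+\sum_iB_i\,\Delta^if$ annihilates $\alpha(A_f)$, which has dimension at least $a$. The degree of this polynomial is less than $a$, so (F1) gives

$$B+\sum_{i<\ell}B_i\,\Delta^if=0. \tag{10}$$

Compute the affine $K$-space $\mathcal A$ of all solutions $f\in\mathcal P_k$ of (10). It contains $\mathcal L$.

We claim that, whenever $f_0+\mathcal F$ is a nonempty affine subspace of $\mathcal A$, every frame of $\mathcal F$ has size $s<\ell$. The right $K[X]$-linear map $\Lambda(f)=\sum_iB_i\,\Delta^if$ vanishes on $\mathcal F$. By property 3 of frames, $\Lambda(G_c)X^b=0$, so $\Lambda(G_c)=0$ for all $c$. If $s\ge\ell$, Lemma 4 applied to $G_1,\dots,G_\ell$ shows that all $B_i$ vanish. Then (10) for $f_0$ gives $B=0$, a contradiction.

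**Step 2: shrinking the space.** Suppose the current space $\mathcal A=f_0+\mathcal F$ has dimension at least $\ell$. We find a proper affine subspace of $\mathcal A$, possibly empty, that still contains $\mathcal L$.

Compute a frame of $\mathcal F$, of size $1\le s<\ell$, together with the map $\Phi$ and the space $W$ of Proposition 7. Put $r=\min(\ell,s+J-1)$. Then

$$(r+1)a>w+\kappa(s)\ge\dim W. \tag{11}$$

If $r=\ell$, this follows from (9). If $r<\ell$, then $J<\ell$, so $Ja\ge w$ and $(r+1)a=sa+Ja>s\bar\kappa+w\ge\kappa(s)+w$.

Let $E=K(\xi)$ be an extension of $K$ of degree $\ell Mn$. Consider the matrix whose rows are the images under $\Phi$ of a basis of $\mathcal F$. By Lemma 6 it has a nonzero $r\times r$ minor. The entries have degree less than $Mn$, so this minor has degree less than $\ell Mn$ and does not vanish at $\xi$.

Gaussian elimination over $E$ therefore finds $r$ coordinates of $\Phi$ whose values at $\xi$ define a $K$-linear map

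$$f\mapsto\big(x_1(f),\dots,x_r(f)\big)\in E^r$$

whose image spans $E^r$ over $E$. Put $x_0(f)=1$.

Project $W$ to its first coordinate and these $r$ coordinates, and evaluate at $\xi$. Call the resulting $K$-space $W'\subseteq E^{r+1}$. By (11), linear algebra over $E$ gives coefficients $b_{j,i}\in E$, not all zero, with

$$\sum_{j=0}^r\ \sum_{i<a}b_{j,i}\,z_j^{q^i}=0\qquad\text{for all }z\in W' .$$

Suppose $f_0+f\in\mathcal L$. By Proposition 7, $W'$ contains $u(\xi^M)\,(x_0(f),\dots,x_r(f))$ for every $u\in A_{f_0+f}$. So the ordinary polynomial

$$\sum_{i<a}\Big(\sum_{j=0}^rb_{j,i}\,x_j(f)^{q^i}\Big)Z^{q^i}\in E[Z]$$

vanishes at all these elements $u(\xi^M)$. There are at least $q^a$ of them, because $u\mapsto u(\xi^M)$ is injective on $U$. Hence the polynomial is zero.

Fix an $i$ for which some $b_{j,i}$ is nonzero, and let $b'_j\in E$ be the $q^i$th root of $b_{j,i}$. We have shown that

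$$b'_0+\sum_{j=1}^rb'_j\,x_j(f)=0\qquad\text{whenever }f_0+f\in\mathcal L. \tag{12}$$

This is a $K$-affine condition on $f$, and it does not hold on all of $\mathcal F$. If it did, $f=0$ would give $b'_0=0$, and the spanning property would then give $b'_1=\dots=b'_r=0$.

Replace $\mathcal A$ by the subspace cut out by (12). After at most $km$ repetitions, $\mathcal A$ is empty or has dimension less than $\ell$. Every step is linear algebra of size polynomial in $m$, $\ell$ and $M$. ∎

**Proof of Theorem 2(b).** Let $\mathcal Y$ be the graph of $y$, so $w=n$, and put $a=n-t$. The condition $(\ell+1)t<D$ is exactly (9). Since $a\le n$, it implies $a>\bar\kappa\ge k-1$. So $a\ge k$, and the hypothesis on $J$ gives $J\ge\ell$ or $Ja\ge n$.

Apply Theorem 9 and test each of the at most $q^{\ell-1}$ candidates. By (6) this finds every codeword within distance $t$. By part (a) there are at most $\ell$ of them. ∎

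### Subspace codes

The Kötter–Kschischang code [15] on the points (3) consists of the spaces

$$\Gamma_f=\{(v,f\cdot v):v\in\alpha(U)\},\qquad f\in\mathcal P_k .$$

A received subspace $\mathcal Y\subseteq\alpha(U)\times L$ differs from $\Gamma_f$ by $\mu=n-\dim(\mathcal Y\cap\Gamma_f)$ deletions and $\iota=\dim\mathcal Y-\dim(\mathcal Y\cap\Gamma_f)$ insertions. The earlier list decoders [11, 13, 14, 18] fold this code or pass to a subcode.

**Corollary 10.** *Take $J=\ell$. Given $\mathcal Y$, one can compute in time $\operatorname{poly}(m,2^\ell,\log q)$ an affine space of dimension at most $\ell-1$ containing every $f$ with $\iota+\ell\mu<D$.*

*Proof.* Identify $U$ with $\alpha(U)$. The inequality $\iota+\ell\mu<D$ is equivalent to $(\ell+1)\dim A_f>\dim\mathcal Y+\kappa(\ell)$. Apply Theorem 9 with the least $a$ that satisfies (9). ∎

## 7. Proof of Theorem 1

Theorem 2 gives list size $\ell$, and a decoder, for every integer radius

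$$t<\frac{\ell}{\ell+1}\Big(n-k+1-\frac{(\ell-1)\gamma}{2}\Big). \tag{13}$$

Write $C=J(J+3)/2$, so that (2) reads $Cn\le h$. In each part $q$, $\ell$ and $J$ are fixed and $m$ is polynomial in $n$. So the construction and the decoder run in polynomial time.

**Part 1.** Take $\ell=\lceil2(1-R)/\varepsilon\rceil$ and $J=\lceil1/R\rceil$. Let $Q$ be the least power of $p$ with $Q\ge2C\ell/\varepsilon$. For each $e\ge2$, take any integer $n$ with

$$\frac{Q^{e-1}}{2C}\le n\le\frac{Q^{e-1}}{C},$$

and let $k=\lceil Rn\rceil$. Then (2) holds and $J\ge n/k$.

We have $\gamma=h/Q\le2Cn/Q\le\varepsilon n/\ell$ and $n-k+1>(1-R)n$. So the right side of (13) exceeds

$$\frac{\ell}{\ell+1}\Big(1-R-\frac\varepsilon2\Big)n\ \ge\ \Big(1-R-\frac\varepsilon2-\frac{1-R}{\ell+1}\Big)n\ >\ (1-R-\varepsilon)n .$$

Finally,

$$m<Qh\le2CQn<4pC^2\ell n/\varepsilon,$$

where $C\le8/R^2$ and $\ell\le3/\varepsilon$.

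**Part 2.** Take $J=\ell$ and $x=\lceil\log_p(Cn)\rceil$. We may assume $x\ge4$, since part 3 covers the finitely many smaller $n$. Put

$$b=\lfloor\sqrt x/2\rfloor,\qquad v=\lceil x/b\rceil,\qquad Q=p^v,\qquad e=b+1 .$$

Then $x\le vb\le x+\sqrt x/2$ and $2\sqrt x\le v=O(\sqrt x)$. Hence

$$h=p^{vb}\ge Cn,\qquad \gamma=p^{vb-v}\le p^{x-\sqrt x}=o(n),\qquad m<p^{vb+v}=n^{1+o(1)} .$$

Now apply (13).

**Part 3.** Take $J=\ell$ and $e=2$, and let $Q$ be the least power of $p$ with $Q\ge Cn$. Then $\gamma=1$ and $m<(pCn)^2$. Also

$$D=\ell(n-k)+1-\binom{\ell-1}{2}.$$

For integers $t$, the condition $(\ell+1)t<D$ is equivalent to $(\ell+1)t\le\ell(n-k)-\binom{\ell-1}{2}$, which is the stated radius. ∎

## References

1. E. Ben-Sasson, T. Etzion, A. Gabizon, N. Raviv. Subspace polynomials and cyclic subspace codes. *IEEE Trans. Inform. Theory* 62 (2016).
2. E. Ben-Sasson, S. Kopparty, J. Radhakrishnan. Subspace polynomials and limits to list decoding of Reed–Solomon codes. *IEEE Trans. Inform. Theory* 56 (2010).
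3. J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, K. Z. Zheng. Algorithmic list decoding of Reed–Solomon codes up to capacity. arXiv:2609.08005.
4. Y. Chen, Z. Zhang. Explicit folded Reed–Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. STOC 2025.
5. A. Couvreur, R. Pratihar. Recursive decoding of binary rank Reed–Muller codes and Plotkin construction for matrix codes. arXiv preprint, October 2025.
6. P. Delsarte. Bilinear forms over a finite field, with applications to coding theory. *J. Combin. Theory Ser. A* 25 (1978).
7. G. D. Forney. Minimal bases of rational vector spaces, with applications to multivariable linear systems. *SIAM J. Control* 13 (1975).
8. E. M. Gabidulin. Theory of codes with maximum rank distance. *Problemy Peredachi Informatsii* 21 (1985).
9. Z. Guo, C. Xing, C. Yuan, Z. Zhang. Random Gabidulin codes achieve list decoding capacity in the rank metric. FOCS 2024; arXiv:2404.13230, with erratum of July 2026.
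10. Z. Guo, C. Xing, C. Yuan, Z. Zhang. Gabidulin codes achieve list decoding capacity with an order-optimal column-to-row ratio. RANDOM 2025.
11. V. Guruswami, S. Narayanan, C. Wang. List decoding subspace codes from insertions and deletions. ITCS 2012.
12. V. Guruswami, A. Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. *IEEE Trans. Inform. Theory* 54 (2008).
13. V. Guruswami, C. Wang, C. Xing. Explicit list-decodable rank-metric and subspace codes via subspace designs. *IEEE Trans. Inform. Theory* 62 (2016). Parameters are quoted from the preliminary version by Guruswami and Wang, arXiv:1311.7084.
14. V. Guruswami, C. Xing. List decoding Reed–Solomon, algebraic-geometric, and Gabidulin subcodes up to the Singleton bound. STOC 2013.
15. R. Kötter, F. R. Kschischang. Coding for errors and erasures in random network coding. *IEEE Trans. Inform. Theory* 54 (2008).
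16. H. W. Lenstra, Jr. Finding isomorphisms between finite fields. *Math. Comp.* 56 (1991).
17. S. Liu, C. Xing, C. Yuan. List decoding of rank-metric codes with row-to-column ratio bigger than 1/2. ICALP 2023.
18. H. Mahdavifar, A. Vardy. List-decoding of subspace codes and rank-metric codes up to Singleton bound. arXiv:1202.0866.
19. N. Raviv, A. Wachter-Zeh. Some Gabidulin codes cannot be list decoded efficiently at any radius. *IEEE Trans. Inform. Theory* 62 (2016); correction, 63 (2017).
20. C. Shangguan, I. Tamo. Combinatorial list-decoding of Reed–Solomon codes beyond the Johnson radius. STOC 2020.
21. V. Shoup. New algorithms for finding irreducible polynomials over finite fields. *Math. Comp.* 54 (1990).
22. A. Wachter-Zeh. Bounds on list decoding of rank-metric codes. *IEEE Trans. Inform. Theory* 59 (2013).
23. C. Xing, C. Yuan. A new class of rank-metric codes and their list decoding beyond the unique decoding radius. arXiv:1509.07337.
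24. C. Yuan, R. Zhu. Random Gabidulin codes achieve list decoding capacity over arbitrary base fields. arXiv:2612.01276.
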